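\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propos}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\CP{\mathbb{CP}}
\def\F{\mathbb F}
\def\T{\mathcal T}
\def\wh{\widehat}
\def\adj{\operatorname{adj}}
\def\id{\operatorname{id}}
\def\pr{\operatorname{pr}}

\begin{document}
\renewcommand{\refname}{Bibliography}

\title{On recovering a covering of $\CP^n$ from its ramification divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite morphism of a smooth projective variety onto $\CP^n$, $n\ge2$,
is determined by its restriction to the ramification divisor, except for some morphisms
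of degrees $3$ and $4$ onto the plane. The orders of ramification, the singularities of
the branch locus, and the monodromy group are arbitrary.
\end{abstract}

\maketitle

This paper takes up the question behind the work of Kulikov \cite{K24,K25} and
Orevkov \cite{Or}: to what extent is a finite morphism $f:X\to\CP^n$ determined by its
ramification? We show (Theorem~\ref{th.main}) that
{\it if $X$ is smooth and $n\ge2$, then $f$ is determined by its restriction to the
ramification divisor $R$, regarded as a scheme.}
Exceptions occur only for $n=2$, between coverings of degrees $4$ and $4$, or $4$ and $3$.
No genericity of any kind is assumed.

For a generic covering of the plane, $R$ is the normalization of the branch curve, and
this special case is Chisini's conjecture \cite{Ch}. Kulikov \cite{K99} and
Nemirovski \cite{N} proved the conjecture in degrees $\ge12$, and Kulikov \cite{K08} proved it for
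generic projections. These results were extended to $n\ge3$ in \cite{K26}.
Worse singularities are treated in \cite{MP,K03,K24,K25,Or}, but the uniqueness theorems there
concern quadratic ramification and restricted classes of germs. In the last three papers
the local monodromy is fixed, the bound is $12$, and the germs must have the
{\it extra property}, which has to be checked family by family. For ramification of higher
order almost nothing was known (see \cite{K23}).

In \S\ref{sect.chisini} we also prove the Chisini theorem, with the sharp bound $5$, for all
simple coverings of the plane with given local monodromy. The extra property is not needed,
and the surfaces may be singular. The examples in \S\ref{sect.ex} show that, even in large
degrees, $R$ can be replaced neither by its image nor by its reduction.

Following \cite{K99}, we work on the fibre product of two coverings. Instead of
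computing intersection numbers on its normalization, we construct an unramified double
covering of the non-normal space itself and extend it by a theorem of Lefschetz type.
The outcome is a monodromy invariant matrix with entries $\pm1$, from which the
equivalence is read off.


\section{The setting}\label{sect.setting}

Throughout the paper $n\ge2$. A {\it covering} is a finite surjective morphism
$f:X\to\CP^n$, where $X$ is an irreducible normal complex projective variety. Coverings
$f_1,f_2$ are {\it equivalent} if $f_1=f_2\circ\varphi$ for an isomorphism $\varphi:X_1\to X_2$.
Let $\deg_pf$ be the local degree of $f$ at $p$, and set
$$
   |R|=\{p\in X\mid \deg_pf>1\},\qquad B=f(|R|).
$$
By purity, these sets have pure codimension $1$. They are empty only when $\deg f=1$.
By \cite{GR}, coverings unramified outside $B$ correspond, up to equivalence, to finite transitive
$\pi_1(\CP^n\setminus B)$-sets. The same is true for germs.

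If $X$ is smooth, the {\it ramification divisor} $R$ is the subscheme defined by the
Jacobian $J(f)$. Its support is $|R|$. A component along which $f$ ramifies with order $r$ has
multiplicity $r-1$ in $R$. We call the component {\it multiple} if $r\ge3$.

A covering is {\it simple} if every meridian of $B$ acts on the sheets as a transposition.
Two coverings of $\CP^2$ have {\it the same passport} (cf.~\cite{K23,K25}) if they have
the same branch curve and, at each point of it, their local monodromy actions become
isomorphic after the fixed sheets are deleted.

Now let $f_i:X_i\to\CP^n$, $i=1,2$, be coverings of degrees $N_i$.
A {\it matching} between them consists of a bijection $\theta:|R_1|\to|R_2|$ and, for each
$p\in|R_1|$, a biholomorphism $\varphi_p:V_p\to V'_p$ between open neighbourhoods of $p$ and
$\theta(p)$ with $f_2\circ\varphi_p=f_1$. For all $q\in V_p\cap|R_1|$ we require that:
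\begin{itemize}
\item[(M1)] $\varphi_p(q)=\theta(q)$;
\item[(M2)] if $\deg_qf_1>2$, then $\varphi_p$ and $\varphi_q$ have the same germ at $q$.
\end{itemize}
Thus no compatibility of germs is required at the points of local degree $2$.

If a matching exists, then $\theta$ is continuous and preserves local degrees, and $f_1,f_2$ have the same
branch locus $B$. Set $U=\CP^n\setminus B$ and
$$
   W=\{(a,b)\in X_1\times X_2\mid f_1(a)=f_2(b)\}.
$$
Let $W^\circ$ be the part of $W$ over $U$. It is dense in $W$ because the $f_i$ are open mappings.

A hat denotes the pull-back under $\C^{n+1}\setminus0\to\CP^n$. So we have connected
$\C^*$-bundles $\wh U\to U$ and $\wh X_i\to X_i$, finite mappings
$\wh f_i:\wh X_i\to\C^{n+1}\setminus0$, and the set
$\wh W\subset\wh X_1\times\wh X_2$ given by $\wh f_1=\wh f_2$.


\section{The Gaffney--Lazarsfeld theorem and a Lefschetz lemma}

The following result is used only to exclude exceptions when $n\ge3$.

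\begin{theorem}\label{th.GL} {\rm(Gaffney and Lazarsfeld \cite{GL}.)}
For any covering $f:X\to\CP^n$ of degree $N$ there is a point $p\in X$ with
$\deg_pf\ge\min(N,n+1)$.
\end{theorem}

For smooth $X_i$, the next lemma follows from the higher connectedness theorem of
Fulton and Lazarsfeld \cite[\S9]{FL}. We include a proof in order to cover normal surfaces.
The passage from the diagonal to a linear subspace is Deligne's device (see \cite{FL}).
All cohomology has coefficients in $\F_2$.

\begin{lemma}\label{lem.lef}
Suppose that $X_1$ and $X_2$ are smooth, or that $n=2$. For any $\tau\in H^1(W)$ there are
$\tau_i\in H^1(\wh X_i)$ such that the pull-back of $\tau$ to $\wh W$ is the
restriction of $\pr_1^*\tau_1+\pr_2^*\tau_2$.
\end{lemma}

\begin{proof}
Let $Z=(\wh X_1\times\wh X_2)/\C^*$, the action being diagonal. This is a $\C^*$-bundle over
$X_1\times X_2$, and it contains $W=\wh W/\C^*$. By the K\"unneth formula for $\wh X_1\times\wh X_2$, it is enough
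to prove that $H^1(Z)\to H^1(W)$ is onto.

Write the points of $\CP^{2n+1}$ as $[x_1:x_2]$ with $x_i\in\C^{n+1}$. The mapping
$g=[\wh f_1:\wh f_2]:Z\to\CP^{2n+1}$ is finite onto the open set $\{x_1\ne0,\,x_2\ne0\}$. This
set contains the linear subspace $\Lambda=\{x_1=x_2\}$ of codimension $n+1$, and $g^{-1}(\Lambda)=W$.

Recall that a constructible complex $K$ on a variety $Y$ lies in ${}^pD^{\ge0}$ if, for each
$j$, the set of points $y$ with $H^j_{\{y\}}(Y,K)\ne0$ has dimension at most $j$ (and is empty for
$j<0$). We use two properties of this class \cite[2.2.5, 4.1.2]{BBD}: it is preserved by
direct images under quasi-finite morphisms, and $H^j_c(Y,K)=0$ for $j<0$ if $Y$ is affine and
$K\in{}^pD^{\ge0}$.

The complex $K_0=\F_2[2n+1]$ on $Z$ lies in ${}^pD^{\ge0}$. This is clear if $Z$ is smooth.
Let $n=2$. The local cohomology of $X_i$ vanishes in degrees $<4$ at a smooth point.
It vanishes in degrees $<2$ at a singular point, since the link is connected.
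Locally $Z$ is $X_1\times X_2\times\C$. Hence, if exactly $s$ of the two projections of $y\in Z$
are singular points, then $H^j_{\{y\}}(Z,K_0)=0$ for $j<5-2s$. Such points $y$ form a set of
dimension at most $5-2s$, as required.

Thus $K=Rg_*K_0\in{}^pD^{\ge0}$. The set $Y=\CP^{2n+1}\setminus\Lambda$ is a union of
$n+1$ affine open sets with affine intersections. By the Mayer--Vietoris spectral sequence, $H^j_c(Y,K)=0$ for
$j<-n$. Since $1-2n<-n$, the last term of the exact sequence
$$
   H^{-2n}(\CP^{2n+1},K)\to H^{-2n}(\Lambda,K)\to H_c^{1-2n}(Y,K)
$$
vanishes. The first two terms are $H^1(Z)$ and $H^1(W)$.
\end{proof}


\section{From an isomorphism of ramification divisors to a matching}

It is a known principle that a map germ is largely determined by its behaviour on the critical
set; see Gaffney and Wilson \cite{GW} and du Plessis and Wilson \cite{PW}.
We need a version which controls the equivalence along the multiple components.
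The proof uses the path method of Moser and Mather.

\begin{lemma}\label{lem.local}
Let $F,G:(\C^n,0)\to(\C^n,0)$ be finite germs, $J=J(F)$, and $\Sigma=\{J=0\}$.
Suppose that $J(0)=0$, that $G=F+Jh$ with $h$ holomorphic, and that $J(G)=uJ$ with $u(0)\ne0$.
Set $F_t=F+tJh$, $t\in\C$. Then:
\begin{itemize}
\item[\rm(i)] $J(F_t)=u_tJ$, where $u_t$ is a polynomial in $t$ with holomorphic coefficients.
  On each multiple component of $\Sigma$ we have $u_t=1+t(u-1)$.
\item[\rm(ii)] Let $\gamma:[0,1]\to\{t\mid u_t(0)\ne0\}$ be a smooth path from $0$ to $1$.
  There is a continuous family of biholomorphic germs $\chi_s$, $s\in[0,1]$, such that
  $\chi_0=\id$, $\;F_{\gamma(s)}\circ\chi_s=F$, and $\chi_s$ fixes $\Sigma$ pointwise.
\item[\rm(iii)] On a component of $\Sigma$ where $J$ vanishes with order $r-1$ we have
  $u_{\gamma(s)}J(\chi_s)^r=1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i). Let $A=dF$, $\;M=d(Jh)=h\,dJ+J\,dh$, and $\xi=\adj(A)h$, where $\adj$ denotes the adjugate matrix.
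In $J(F_t)=\det(A+tM)$ the coefficient of $t$ is congruent to $dJ(\xi)$ modulo $J$.
The coefficients of the higher powers of $t$ lie in the ideal of $2\times2$ minors of $M$.
Since $h\,dJ$ has rank at most $1$, this ideal is contained in
$J\cdot(J,\partial_1J,\dots,\partial_nJ)$. Putting $t=1$, we obtain
\begin{equation}\label{eq.tangent}
   dJ(\xi)\in(J).
\end{equation}
Hence $J$ divides all the coefficients. On a multiple component, $J$ and all the $\partial_kJ$ vanish.
So $u_t$ has degree at most $1$ in $t$ there, and $u_0=1$, $u_1=u$.

\smallskip
(ii). By \eqref{eq.tangent}, the field $\xi$ is tangent to $\Sigma$ at its smooth points.
Also $A\xi=Jh=0$ on $\Sigma$. The mapping $F|_\Sigma$ is finite, hence generically an immersion. Therefore
$\xi=0$ on $\Sigma$.

Let $\xi_t=\adj(A+tM)h$. Its $k$-th coordinate is the determinant of $A+tM$ with the $k$-th column
replaced by $h$. Modulo $J$, the columns of $M$ are multiples of $h$. Thus $\xi_t\equiv\xi$ modulo $J$,
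and $\xi_t=0$ on $\Sigma$. We also have
$$
    dF_t(\xi_t)=J(F_t)\,h=u_t\,\partial F_t/\partial t .
$$
The fields $-\gamma'(s)\,\xi_{\gamma(s)}/u_{\gamma(s)}$ are holomorphic in a common neighbourhood
of $0$ and vanish on $\Sigma$. Their flow $\chi_s$ has the required properties.

\smallskip
(iii). Near a generic point of the component, $J=z^{r-1}\cdot(\text{unit})$ for a coordinate $z$.
Since $\chi_s$ fixes $\{z=0\}$ pointwise, we have $(z\circ\chi_s)/z=J(\chi_s)$ there, and hence
$(J\circ\chi_s)/J=J(\chi_s)^{r-1}$. It remains to take the Jacobians in $F_{\gamma(s)}\circ\chi_s=F$.
\end{proof}

\begin{propos}\label{prop.match}
Let $X_1$ and $X_2$ be smooth, and let $\theta:R_1\to R_2$ be an isomorphism of schemes such that
$f_2\circ\theta=f_1|_{R_1}$. Then $f_1$ and $f_2$ admit a matching.
\end{propos}

\begin{proof}
For each $p\in|R_1|$, extend $\theta$ to a biholomorphic germ $\psi_p:(X_1,p)\to(X_2,\theta(p))$.
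This is obviously possible if $R_1$ is smooth at $p$. Otherwise $T_pR_1=T_pX_1$, and any
holomorphic extension is biholomorphic. In local coordinates, $F=f_1$ and $G=f_2\circ\psi_p$
satisfy the hypotheses of Lemma~\ref{lem.local}. Let $u^{(p)}=J(G)/J(F)$.

Let $C$ be a multiple component of $R_1$ and let $I_C$ be its reduced ideal. We claim that $u^{(p)}|_C$ does
not depend on the choices made. It does not depend on the coordinates, since $F=G$ on $C$.
Two extensions of $\theta$ differ by a germ $\beta$ which is the identity modulo $J$, and hence
modulo $I_C^2$. Then $J(\beta)=1$ and $(J\circ\beta)/J=1$ on $C$, which proves the claim.
So the functions $u^{(p)}|_C$ glue to a holomorphic function on the compact irreducible variety $C$.
This function is a constant $\lambda_C\ne0$.

For every $\lambda\in\C^*$, fix a smooth path $\gamma_\lambda$ from $0$ to $1$ on which
$1+t(\lambda-1)\ne0$. Let $\lambda^{1/r}$ be the value obtained by continuing
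$(1+t(\lambda-1))^{1/r}$ along $\gamma_\lambda$, starting from $1$.

Apply Lemma~\ref{lem.local}(ii) at each $p\in|R_1|$. If $p$ lies on a multiple component, use
the path $\gamma_\lambda$ with $\lambda=u^{(p)}(p)$. This $\lambda$ equals $\lambda_C$ for every multiple
component $C$ through $p$, and the path is admissible by Lemma~\ref{lem.local}(i).
At the other points use any admissible path. Denote the resulting germ $\chi_1$ by $\chi^{(p)}$ and set
$\varphi_p=\psi_p\circ\chi^{(p)}$. Then $f_2\circ\varphi_p=f_1$, and $\varphi_p=\theta$ on $|R_1|$.
By Lemma~\ref{lem.local}(i),\,(iii) and continuity in $s$,
\begin{equation}\label{eq.root}
    J(\chi^{(p)})=1/\lambda_C^{1/r}
\end{equation}
on each multiple component $C$, where $r$ is the order of ramification along $C$.
Choose $V_p$ so small that all these identities hold in $V_p$. Then (M1) holds.

To check (M2), let $q\in V_p\cap|R_1|$ and suppose that the germ $\alpha=\varphi_q^{-1}\circ\varphi_p$
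at $q$ is not the identity. Since $f_1\circ\alpha=f_1$, it has finite order $k>1$ and is
linearizable. It fixes the hypersurface $|R_1|$ pointwise. Hence, in suitable coordinates at $q$,
$$
   |R_1|=\{z_1=0\},\qquad \alpha(z_1,z')=(\zeta z_1,z'),\qquad f_1(z_1,z')=g(z_1^k,z'),
$$
where $\zeta$ is a primitive $k$-th root of unity and $g$ is holomorphic.
If $\{z_1=0\}$ were a multiple component, then $\psi_p$ and $\psi_q$ would have the same
differential at $q$, and \eqref{eq.root} would give $\zeta=J(\alpha)=1$.
So $J(f_1)=kz_1^{k-1}J(g)$ is $z_1$ times a unit. Thus $k=2$ and $g$ is invertible, i.e.~$\deg_qf_1=2$.
\end{proof}


\section{The main lemma: a matrix of signs}\label{sect.sign}

By a {\it sign system} we mean a local system of real Euclidean lines. Up to isometry, the sign
systems on a variety correspond to the classes in its $H^1(\,\cdot\,;\F_2)$.

Let $\T_i$ be a sign system on $\wh X_i$. For $x\in\wh U$ set
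$$
    \Omega_i=\wh f_i^{-1}(x),\qquad E_i=\bigoplus_{a\in\Omega_i}\T_{i,a}.
$$
As $x$ varies, the $E_i$ form local systems of Euclidean spaces on $\wh U$.
A {\it frame} of $E_i$ is a choice of a unit vector $e_a$ in each summand.
When frames are chosen, an operator $E_1\to E_2$ is a matrix whose columns are indexed by
$\Omega_1$ and whose rows are indexed by $\Omega_2$. A change of frames changes the signs of some rows and columns.
For a mapping $\iota$ from a set of columns to a set of rows, let $M(\iota)$ be the matrix with $-1$ in
the positions $(\iota(a),a)$ and $+1$ elsewhere.

If $x$ is close to a point $x_0\in\C^{n+1}\setminus0$, then $\Omega_i$ splits into
{\it blocks} $\Omega_i^p$, $p\in f_i^{-1}([x_0])$, of cardinality $\deg_pf_i$. They are the orbits of
the local monodromy at $x_0$.

\begin{lemma}\label{lem.main}
Suppose that $f_1$ and $f_2$ admit a matching, and that $X_1,X_2$ are smooth or $n=2$.
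Then there are sign systems $\T_i$ and a morphism of local systems $H:E_1\to E_2$ on $\wh U$
with the following properties.
\begin{itemize}
\item[\rm(i)] In any frames, all the entries of $H$ are $\pm1$.
\item[\rm(ii)] For any $x_0\in\C^{n+1}\setminus0$ and $x\in\wh U$ close to it, there are frames
  whose vectors are permuted, without signs, by the local monodromy at $x_0$, and in which $H$ has the following form.
  Its submatrix on $\Omega_2^{p'}\times\Omega_1^p$ is $\pm M(\varphi_p)$ if $p\in|R_1|$ and
  $p'=\theta(p)$. For any other pair $(p,p')$, all the entries of this submatrix are equal.
\item[\rm(iii)] In some frames, any two columns of $H$ differ in exactly two places.
\item[\rm(iv)] If $N_1\ne1,4$, then in some frames $H=M(\iota)$ for an injection
  $\iota:\Omega_1\to\Omega_2$. If $N_1=4$, then $N_2\ge3$.
\end{itemize}
Statements {\rm(iii)} and {\rm(iv)} also hold for the transpose $H^t$, with the subscripts $1$ and $2$ exchanged.
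\end{lemma}

\begin{proof}
(i), (ii). Let $\Theta\subset W$ be the graph of $\theta$. It is compact.
To each $w\in W$ we assign an open neighbourhood $W_w$ and a locally constant function
$\delta_w:W_w\cap W^\circ\to\{\pm1\}$. For $w\notin\Theta$ set $W_w=W\setminus\Theta$ and $\delta_w=1$.
For $w=(p,\theta(p))$ set
$$
   W_w=W\cap(V_p\times V'_p),\qquad
   \delta_w(a,b)=\begin{cases}-1&\text{if }b=\varphi_p(a),\\ \phantom{-}1&\text{otherwise.}\end{cases}
$$
We claim that, near any $w'\in W_w$, either $\delta_w=\delta_{w'}$ identically or
$\delta_w=-\delta_{w'}$ identically. This is trivial for $w\notin\Theta$. Let $w=(p,\theta(p))$ and $w'=(q,q')$.
There are three cases.
\begin{itemize}
\item $q'\ne\varphi_p(q)$. Then $w'\notin\Theta$ by (M1), and $\delta_w=1$ near $w'$.
\item $q'=\varphi_p(q)$ and $q\notin|R_1|$. Then $w'\notin\Theta$. Near $w'$ the space $W$ coincides with
  the graph of $\varphi_p$, so $\delta_w=-1$.
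\item $q'=\varphi_p(q)$ and $q\in|R_1|$. Then $w'\in\Theta$. If $\varphi_p$ and $\varphi_q$ have the same germ at $q$, then
  $\delta_w=\delta_{w'}$ near $w'$. If not, then $\deg_qf_1=2$ by (M2), and the two germs differ by the
  involution which exchanges the two sheets. So, near $w'$, each point of $W^\circ$ lies on exactly one of the two graphs,
  and $\delta_w=-\delta_{w'}$.
\end{itemize}

Let $j:W^\circ\to W$ be the inclusion. By the claim, the functions $\delta_w$ are local unit generators of
a sign system $\T\subset j_*\R$ on $W$. Over $W^\circ$ it has the unit section $\mathbf 1$, the constant function.
By Lemma~\ref{lem.lef}, the pull-back of $\T$ to $\wh W$ is isometric to the restriction of
$\pr_1^*\T_1\otimes\pr_2^*\T_2$ for some sign systems $\T_i$. Fix such an isometry.
At $(a,b)\in\Omega_1\times\Omega_2$ we can then write $\mathbf 1=h_{ba}\,e_a\otimes e_b$ with $h_{ba}=\pm1$. Set
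$$
    He_a=\sum_{b\in\Omega_2}h_{ba}e_b .
$$
This operator does not depend on the frames and commutes with parallel transport. This proves (i).

For (ii), choose a unit section $t_p$ of $\T_i$ near each point $(p,x_0)\in\wh X_i$, and use the values of these
sections as frames. Near the point of $\wh W$ over $x_0$ and $w=(p,p')$, the generator $\delta_w$
corresponds to $\varepsilon\,t_p\otimes t_{p'}$ with a constant sign $\varepsilon$.
Hence $h_{ba}=\varepsilon\,\delta_w(a,b)$ on $\Omega_2^{p'}\times\Omega_1^p$.

\smallskip
(iii). Call distinct sheets $a,a'\in\Omega_1$ {\it adjacent} if one of the vectors $e_a\pm e_{a'}$ is an
eigenvector of $H^tH$ with eigenvalue $4$. This relation does not depend on the frames and is preserved by
parallel transport. If $a\ne a'$ lie in the same block $\Omega_1^p$, then $p\in|R_1|$, and (ii) gives
$$
   H(e_a-e_{a'})=-2\varepsilon\,(e_{\varphi_p(a)}-e_{\varphi_p(a')}),\qquad
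   H^t(e_{\varphi_p(a)}-e_{\varphi_p(a')})=-2\varepsilon\,(e_a-e_{a'}).
$$
So $a$ and $a'$ are adjacent. Therefore a meridian sends each sheet to itself or to an adjacent one.
The group $\pi_1(\wh U)$ is generated by meridians, because $\C^{n+1}\setminus0$ is simply connected,
and it acts transitively on $\Omega_1$. Hence the adjacency graph is connected.

Take a spanning tree of this graph. Choose the frame of $E_1$ so that $H^tH(e_a-e_{a'})=4(e_a-e_{a'})$ for each
edge $aa'$ of the tree. By linearity, the same equality holds for all $a\ne a'$. Thus
$|He_a-He_{a'}|^2=8$. Each place where the two columns differ contributes $4$ to this number.

\smallskip
(iv). Keep this frame of $E_1$, and choose the frame of $E_2$ so that all the entries of the first column are $+1$.
By (iii), the positions of $-1$ in the other columns form $N_1-1$ two-element subsets of $\Omega_2$,
any two of which have exactly one common element. If $N_1=4$, this forces $N_2\ge3$.
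Such subsets either all contain a common element $b$, or they are the three sides of a triangle.
So $b$ exists when $N_1\ne1,4$. After changing the sign of $e_b$, each column contains exactly one $-1$,
and these entries lie in distinct rows.

The last assertion holds because (i) and (ii) are symmetric in the two coverings.
\end{proof}


\section{The main theorem}

\begin{theorem}\label{th.main}
Let $f_i:X_i\to\CP^n$, $n\ge2$, $i=1,2$, be coverings. Suppose that one of the following conditions holds.
\begin{itemize}
\item[\rm(a)] $X_1$ and $X_2$ are smooth, and there is an isomorphism of schemes $\theta:R_1\to R_2$ between
  the ramification divisors such that $f_2\circ\theta=f_1|_{R_1}$.
\item[\rm(b)] $n=2$, and $f_1$ and $f_2$ admit a matching.
\end{itemize}
Then $f_1$ and $f_2$ are equivalent, unless $n=2$, one of the degrees is $4$, and the other is $3$ or $4$.
\end{theorem}

\begin{proof}
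By Proposition~\ref{prop.match}, a matching exists in both cases, so Lemma~\ref{lem.main} applies.
If $B=\varnothing$, then both $f_i$ are isomorphisms. Assume from now on that $N_1,N_2\ge2$.
Since $\pi_1(\wh U)\to\pi_1(U)$ is onto, it is enough to find a bijection $\Omega_1\to\Omega_2$
which commutes with $\pi_1(\wh U)$.

\smallskip
{\it Case 1. Neither degree is $4$.}
By Lemma~\ref{lem.main}(iv), applied to $H$ and to $H^t$, we have $N_1=N_2=N$, and $H=M(\iota)$ in some frames,
where $\iota$ is a bijection. If $N=2$, then every meridian acts as the transposition on both fibres, and we are done.

Let $N\ne2$. We show that $\iota$ is unique. Suppose that $M(\iota')$ is obtained from $M(\iota)$ by changing
the signs of some rows and columns. In both matrices, the scalar product of any two distinct columns is $N-4\ne0$.
So all the columns are multiplied by the same sign. The same is true for the rows. Hence
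$M(\iota')=\pm M(\iota)$. Each column of either matrix contains exactly one $-1$, and $N>2$. Therefore the sign is $+$, and $\iota'=\iota$.

An element $\gamma\in\pi_1(\wh U)$ commutes with $H$. It takes frames in which $H=M(\iota)$ to frames in
which $H=M(\gamma\iota\gamma^{-1})$. Thus $\gamma\iota\gamma^{-1}=\iota$, as required.

\smallskip
{\it Case 2. One degree is $4$ and the other is not.}
Let $N_1=4$. Lemma~\ref{lem.main}(iv) gives $N_2\ge3$ when applied to $H$, and $N_2\le4$ when applied to $H^t$.
So $N_2=3$. If $n\ge3$, then $f_1$ has a point of local degree $4$ by Theorem~\ref{th.GL}. This is impossible, since
$\theta$ preserves local degrees. Hence $n=2$.

\smallskip
{\it Case 3. $N_1=N_2=4$ and $n\ge3$.}
By Lemma~\ref{lem.main}(iii), the columns of $H$ are pairwise orthogonal, and hence so are the rows.
Define the {\it parity} of a vector in $\{\pm1\}^4$ as the product of its entries. Two such vectors have
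scalar product $\pm2$ if and only if their parities are opposite. In particular, all the rows of $H$ have the same parity.

Let $\Omega_3$ be the set of pairs $\{v,-v\}\subset E_1$ such that all the coordinates of $v$ are $\pm1$ and
all the coordinates of $Hv$ are $\pm2$. The latter condition says that the parity of $v$ is opposite to that of the rows.
So $\Omega_3$ has four elements. It does not depend on the frames, and $\pi_1(\wh U)$ acts on it.

Suppose that this action has a fixed point $\{v,-v\}$. Take the frames in which $v=(1,1,1,1)$ and $Hv=(2,2,2,2)$.
Each row of $H$ then contains exactly one $-1$, and the rows are distinct. So $H=M(\iota)$ for a bijection $\iota$.
This bijection depends only on $\{v,-v\}$, hence it commutes with the monodromy, and we are done.

Suppose now that there is no fixed point. The kernel of $\pi_1(\wh U)\to\pi_1(U)$ is generated by the loop in a fibre $\C^*$.
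This loop acts on $E_1$ as $\pm\id$, because $X_1$ is connected. Hence $\pi_1(U)$ acts on $\Omega_3$.
The action defines either a covering of $\CP^n$ of degree $4$ or two coverings of degree $2$.
In the first case, there is a point of local degree $4$ by Theorem~\ref{th.GL}.
In the second case, the two branch hypersurfaces have a common point.
In both cases we find a point $x_0\in\C^{n+1}\setminus0$ at which the local monodromy has no fixed point on $\Omega_3$.

Take the frames of Lemma~\ref{lem.main}(ii) at $x_0$. Every vector in $\{\pm1\}^4$ which is constant on the blocks
is invariant under the local monodromy. If some block of $\Omega_1$ consists of one sheet, then such vectors exist of both
parities, and one of them gives a fixed point in $\Omega_3$.
Otherwise the blocks of $\Omega_1$ have cardinalities $(4)$ or $(2,2)$, and $\theta$ matches them with all the blocks of $\Omega_2$.
By Lemma~\ref{lem.main}(ii), each row of $H$ then contains an odd number of entries $-1$. So
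$(1,1,1,1)$ gives a fixed point in $\Omega_3$. This contradiction completes the proof.
\end{proof}

\begin{remark}
The three sets $\Omega_1,\Omega_2,\Omega_3$ in Case 3 correspond to the three orthogonal frames of $\R^4$ which are
permuted by the triality of the root system $D_4$.
\end{remark}


\section{Examples: the hypotheses cannot be weakened}\label{sect.ex}

\begin{example}\label{ex.small}
{\it Small degrees} (Chisini \cite{Ch}, Catanese \cite{Ca}). The curve dual to a smooth cubic is the branch curve of
four non-equivalent generic coverings, one of degree $3$ and three of degree $4$.
For each of them, $R$ is the normalization of this curve. So both exceptions in Theorem~\ref{th.main} occur.
\end{example}

\begin{example}\label{ex.branch}
{\it The branch curve is not enough.} Let $k\ge2$, $\;d=k^2+k-1$, and $m=k^3-k=(k-1)(d+1)$.
The numbers $d$ and $m$ are coprime. Consider the following two germs from the classification in
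\cite{K25}, written as in \cite[\S5]{Or}:
$$
  F_1=\Big(\frac{(k^2-1)x^k+k\,y^{k^2-1}}{d},\;xy\Big),\qquad
  F_2=\Big(\frac{(d+1)xy^{k-1}-x^{d+1}}{d},\;y\Big).
$$
They are weighted homogeneous of degrees $(m,d)$ when $(x,y)$ have the weights $(k^2-1,k)$ and $(k-1,d)$ respectively.
Hence $\deg F_1=d$ and $\deg F_2=d+1$. Up to constant factors, the Jacobians are $x^k-y^{k^2-1}$ and $x^d-y^{k-1}$, and
$$
    F_1(s^{k^2-1},s^k)=F_2(s^{k-1},s^d)=(s^m,s^d).
$$
So both mappings are simply branched over the curve $u^d=v^m$.

Let $P$ and $Q$ be generic forms on $\CP^2$ of degrees $m$ and $d$. Their zero curves meet transversally.
By Bertini's theorem, $B=\{P^d=Q^m\}$ is reduced and smooth outside $\{P=Q=0\}$. All the points of $B$ are
unibranch, so $B$ is irreducible. Define $X_i$ by the equation $F_i(x,y)=(P,Q)$ in the total space of
$\mathcal O(k^2-1)\oplus\mathcal O(k)$ for $i=1$, and of $\mathcal O(k-1)\oplus\mathcal O(d)$ for $i=2$.

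Near a common zero of $P$ and $Q$, the projection $X_i\to\CP^2$ is the germ $F_i$. Near any other point of $B$, it is
a union of a fold and of unramified sheets. So $X_i$ is smooth. It is connected, because some fibres consist of one point.
We obtain two simple coverings by smooth surfaces with the same irreducible branch curve and with
different, arbitrarily large degrees $d$ and $d+1$.
\end{example}

\begin{example}\label{ex.reduced}
{\it The reduced ramification curve is not enough, even together with the passport.}
This is a ramified variant of \cite[Proposition~1]{K23}.
Let $b\ge2$, let $T$ be an abelian surface, and embed $T$ by a very ample line bundle $L$ which is a $b$-th power.
Let $g:T\to\CP^2$ be a generic projection. Its ramification curve $D\in|L^3|$ is smooth and irreducible, and
$g|_D$ is birational onto its image \cite{CF}.

Each of the $b^4$ line bundles $M$ with $M^b\cong L^3$ defines a smooth cyclic covering $X_M\to T$ of degree $b$ branched over $D$.
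Let $f_M:X_M\to\CP^2$ be its composition with $g$. The ramification divisor of $f_M$ is $(2b-1)D_M$, where $D_M$ is a copy of $D$
with normal bundle $M|_D$. All the $f_M$ have the same restriction to $D_M=D$. They are isomorphic over any small ball in $\CP^2$,
and a meridian acts as a single cycle of length $2b$.

An equivalence between $f_M$ and $f_{M'}$ must induce the identity on $D$, since $g|_D$ is birational. Hence $M|_D\cong M'|_D$.
By the Lefschetz theorem, $\operatorname{Pic}^0T\to\operatorname{Pic}^0D$ is injective, so $M\cong M'$.
Thus the $f_M$ are pairwise non-equivalent. Their degree $b\,(L\cdot L)$ can be made arbitrarily large.
\end{example}


\section{Chisini theorems without the extra property}\label{sect.chisini}

\begin{theorem}\label{th.passport}
Two simple coverings of $\CP^2$ by normal surfaces which have the same passport are equivalent,
unless one of the degrees is $4$ and the other is $3$ or $4$.
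\end{theorem}

\begin{proof}
For each $y\in B$, choose an isomorphism between the two local monodromy actions with the fixed sheets deleted.
The remaining orbits correspond to the points of $|R_i|$ over $y$. So we obtain a bijection $\theta:|R_1|\to|R_2|$ and,
by \cite{GR}, biholomorphisms $\varphi_p$ with $f_2\circ\varphi_p=f_1$ and $\varphi_p(p)=\theta(p)$.

Choose $V_p$ so small that $f_1(V_p\setminus\{p\})$ contains no singular point of $B$.
Over a smooth point of $B$, each covering has only one ramification point, and its local degree is $2$.
This gives (M1) and (M2), and Theorem~\ref{th.main}(b) applies.
\end{proof}

In the terminology of \cite{K25}, Theorem~\ref{th.passport} implies the Chisini Theorem with constant $5$ for
the whole class $\mathcal F_{(2)}$. It answers the question at the end of the introduction to \cite{K25}, and it contains the
Chisini theorems with constant $12$ from \cite{K24}, \cite{K25}, and \cite[\S6]{Or}. By Examples~\ref{ex.small} and
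\ref{ex.branch}, the constant cannot be lowered and the local monodromy cannot be dropped from the passport.

When $R$ is normal, the branch locus alone suffices.

\begin{corollary}\label{cor.normal}
Let $f_i:X_i\to\CP^n$, $i=1,2$, be coverings by smooth varieties with the same branch locus $B$. Suppose that each
scheme $R_i$ is normal and is mapped birationally onto $B$. Then $f_1$ and $f_2$ are equivalent,
unless $n=2$, one of the degrees is $4$, and the other is $3$ or $4$.
\end{corollary}

\begin{proof}
Both $R_1$ and $R_2$ are the normalization of $B$. Apply Theorem~\ref{th.main}(a).
\end{proof}

For $n=2$ this covers all simple coverings with smooth $X$ and smooth $R$, in particular those of Chisini's conjecture and those of \cite{MP}.
For $n\ge3$ it applies to the coverings which are generic outside codimension three in the sense of \cite{K26}. Indeed,
their divisor $R$ is reduced and is smooth over the smooth, nodal, and cuspidal points of $B$, so it is normal by Serre's criterion.
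Hence, for $n\ge3$, the uniqueness theorem of \cite{K26} holds with no restriction on the degrees.

\begin{remark}
Kulikov \cite{K23} asks which coverings of the plane are determined by their passports. He shows that there is no general Chisini theorem when a
meridian acts as a product of several disjoint transpositions. Suppose that it acts as a single cycle of length $r$.
There is such a theorem for $r=2$ (Theorem~\ref{th.passport}), and there is none for even $r\ge4$ (Example~\ref{ex.reduced}).
For odd $r$ we do not know whether the passport alone suffices. Theorem~\ref{th.main}(a) holds for every $r$.
\end{remark}


\end{document}
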